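\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Superexponentially small spectral gaps in the quantum annealing of mean field spin glasses}
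\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $p\geq3$, the minimum spectral gap of the quantum adiabatic algorithm for the Ising $p$-spin glass is $\exp(-\Theta(N\log N))$ with high probability, and that it is attained at a polynomially small transverse field. This confirms, for these models, a scenario proposed by Altshuler, Krovi and Roland. We view the ground state as the invariant measure of a local reversible dynamics, and bound the gap through a barrier for the overlap of a quantum replica with a classical one. To show that the anneal must cross this barrier, we prove chaos in the transverse field: already at a field of size $N^{-a}$, for a small $a>0$, the ground state is asymptotically orthogonal to the classical optimum. The proof uses neither a perturbation series nor the Parisi formula.
\end{abstract}
\maketitle

\section{Introduction}

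This paper determines the logarithmic order of the smallest spectral gap met by the quantum adiabatic algorithm on the Ising $p$-spin glass, for every fixed $p\geq3$. The gap is $\exp(-\Theta(N\log N))$, so its inverse is larger than the cost of exhaustive search. It closes at the very end of the anneal, far from the quantum phase transition.

The adiabatic algorithm \cite{KN98,FGGS00} tries to optimize a function on the hypercube by following the ground state of a quantum Hamiltonian while a transverse field is turned off. The adiabatic theorem guarantees success after a time polynomial in $N$ and in the inverse of the minimum gap \cite{JRS07}. The size of this gap on random problems has a large physics literature, for which we refer to the review \cite{BFKSZ13}. Two obstructions have been proposed. One is a first order phase transition at a field of order one, which should give an exponentially small gap \cite{Gol90,JKKM08}. The other is an avoided crossing, at a small field, between distant near-optimal configurations \cite{AC09,AKR10,FGGGMS11}.

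Altshuler, Krovi and Roland \cite{AKR10} argued by perturbation theory that such crossings are typical for random Exact Cover, and they expected the same for other hard problems. They predicted that the crossings occur at a field that is an inverse power of $N$, and that they produce a gap of order $\exp(-cN\log N)$. This prediction was disputed by Knysh and Smelyanskiy \cite{KS10}. See \cite{Kny16} for a later study of bottlenecks inside the glass phase.

Rigorous results are fewer. Exponentially small gaps are known for specially designed instances \cite{DMV01,Rei04}. For the Random Energy Model, which is the formal limit $p\to\infty$, Adame and Warzel \cite{AW15} proved that the minimum gap is at most $2^{-N/6+o(N)}$. The low energy spectrum of that model was described by Manai and Warzel \cite{MW23}. There the ground state stays localized at the classical optimum when the field is weak. We know of no published proof of the scenario of \cite{AKR10} for any of the standard random optimization problems, nor of an exponential upper bound on the gap of the $p$-spin model at fixed $p$.

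Our approach comes from the work of Ben Arous and Jagannath \cite{BAJ18} on classical dynamics. They showed that the spectral gap of a local reversible dynamics is exponentially small if the overlap of two replicas has two likely values separated by an exponentially rare one. They also observed that, in the absence of a $2$-spin term, such a barrier is found just next to overlap zero. After conjugation by its ground state, the annealing Hamiltonian becomes the generator of a local reversible dynamics, so the same idea applies. We take one replica from the quantum ground state, and for the other we take the classical optimum. Because tunnelling is weak at a small field, the barrier is then superexponentially deep.

What remains is to show that both sides of the barrier are likely at some field. In \cite{BAJ18} this is a consequence of replica symmetry breaking. Here we obtain it by continuity in the field, once we know that a small field moves the ground state far from the classical optimum. This is the main difficulty of the paper. It is an analogue of chaos in temperature, for which see \cite{Pan16,AL26}, but our proof is of a different kind.

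\subsection{The quantum $p$-spin model}

Fix $p\geq3$ and let $\Sigma_N=\{-1,1\}^N$. For $I=(i_1,\dots,i_p)\in[N]^p$ write $\tau_I=\tau_{i_1}\cdots\tau_{i_p}$. Let $g=(g_I)$ have the standard Gaussian law $\gamma$, and set
\[
H(\tau)=H_g(\tau)=N^{-(p-1)/2}\sum_{I\in[N]^p}g_I\tau_I .
\]
Then $\E H(\sigma)H(\tau)=NR(\sigma,\tau)^p$, where $R(\sigma,\tau)=\frac1N\sum_i\sigma_i\tau_i$ is the \emph{overlap}. Almost surely $H$ has a unique maximizer $\sigma_*$, up to sign when $p$ is even.

Let $\tau^k$ be $\tau$ with its $k$-th coordinate flipped, and define $X_k$ on $\ell^2(\Sigma_N)$ by $X_k\psi(\tau)=\psi(\tau^k)$. Functions act by multiplication. For a \emph{transverse field} $\Gamma\geq0$, let
\[
K_\Gamma=H+\Gamma\sum_{k=1}^NX_k .
\]
The quantum Hamiltonian is $-K_\Gamma$, and the algorithm lowers $\Gamma$ from $\infty$ to $0$. For $\Gamma>0$ the top eigenvalue of $K_\Gamma$ is simple and has a positive unit eigenvector $\psi_\Gamma$, the \emph{ground state}. We write $\pi_\Gamma=\psi_\Gamma^2$ for the corresponding probability measure on $\Sigma_N$.

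The \emph{spectral gap} $\lambda_1(\Gamma)$ is the difference between the two largest eigenvalues of $K_\Gamma$. When $p$ is even, the algorithm never leaves the subspace of even functions, and we compute $\lambda_1$ in that subspace. This removes the trivial degeneracy between $\sigma_*$ and $-\sigma_*$.

Our main result is the following.

\begin{thm}\label{thm:main}
For every $p\geq3$ there is a $c>0$ such that, with probability tending to one,
\[
e^{-9N\log N}\leq\min_{\Gamma\geq0}\lambda_1(\Gamma)\leq e^{-cN\log N},
\]
and every $\Gamma$ with $\lambda_1(\Gamma)\leq e^{-cN\log N}$ lies in $[N^{-4},N^{-c/3}]$.
\end{thm}

\subsection{Overlap barriers and chaos in the transverse field}

We now state the results from which Theorem \ref{thm:main} follows.

\begin{defn}
Let $\nu\in(0,1)$ and $b>0$. A function $H$ on $\Sigma_N$ has a \emph{$(\nu,b)$-barrier around $\sigma$} if $H(\tau)\leq\max H-bN$ whenever $\nu/2\leq|R(\tau,\sigma)|\leq\nu$.
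\end{defn}

The first result is deterministic. It says that the gap is small if the ground state has to cross a barrier.

\begin{thm}\label{thm:gap}
Let $H$ be a function on $\Sigma_N$ whose maximizers lie in $\{\sigma_*,-\sigma_*\}$, and which has a $(\nu,b)$-barrier around $\sigma_*$. Suppose that for some $0<\Gamma_1\leq b$,
\[
\pi_{\Gamma_1}\big(|R(\cdot,\sigma_*)|>3\nu/4\big)\leq1/2 .
\]
Then there is a $\Gamma\in(0,\Gamma_1]$ with $\lambda_1(\Gamma)\leq4N2^N\,\Gamma_1(\Gamma_1/b)^{2\lfloor\nu N/8\rfloor}$.
\end{thm}

The next two results verify these hypotheses for the $p$-spin model.

\begin{thm}\label{thm:barrier}
For every $p\geq3$ there are $\nu,b>0$ such that $H$ has a $(\nu,b)$-barrier around $\sigma_*$ with probability tending to one.
\end{thm}

For even $p$, barriers of this kind are known from Guerra--Talagrand bounds \cite{BAJ18,CGPR19,GJ21}. We need a quantitative version that also covers odd $p$, and we prove it by a different argument.

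\begin{thm}[Chaos in the transverse field]\label{thm:chaos}
For every $p\geq3$ there is an $a>0$ such that the following holds. If $A<\infty$ and $(\Gamma_N)$ is a deterministic sequence with $N^{-a}\leq\Gamma_N\leq A$, then
\[
\lim_{N\to\infty}\E\sum_{\tau}\pi_{\Gamma_N}(\tau)\,|R(\tau,\sigma_*)|=0 .
\]
\end{thm}

In particular, stopping the anneal at such a field and measuring does not give a configuration close to the optimum.

The reason for Theorem \ref{thm:chaos} is a difference of tails. Consider a spin whose local field at $\sigma_*$ is a large number $L$. Competing classical configurations flip this spin with a probability that decays like $e^{-cL^2}$. The transverse field flips it with a probability that decays only like a power of $L$. The precise values of the large local fields are therefore almost irrelevant to the classical problem, while they make the quantum energy near $\sigma_*$ fluctuate by a power of $N$. On the other hand, there is always a state far from $\sigma_*$ that is nearly optimal. These two facts are compatible only if the ground state is itself far from $\sigma_*$. That quantum corrections should reorder nearly degenerate configurations is the heuristic of \cite{AKR10}. We make it rigorous by an integration by parts.

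Finally, the matching lower bound holds for any $H$.

\begin{thm}\label{thm:lower}
For every function $H$ on $\Sigma_N$ and every $\Gamma>0$,
\[
\lambda_1(\Gamma)\geq2\Gamma\,e^{-2(\max H-\min H+N)}\Big(\frac{\Gamma}{1+\Gamma}\Big)^{2N}.
\]
\end{thm}

At a fixed field, and in particular at the phase transition, the gap of the $p$-spin model is thus no worse than exponentially small.

\begin{rem}
Theorem \ref{thm:main} concerns the gap, which is the quantity that enters the adiabatic theorem. It makes no claim about schedules that leave the ground state and later return to it. We do not treat Exact Cover, or the case $p=2$, where our proof of the barrier fails. The exponents $a$ and $c$ are not optimized.
\end{rem}

\begin{quest}
Does $(N\log N)^{-1}\log\min_\Gamma\lambda_1(\Gamma)$ converge in probability? If so, what is the limit?
\end{quest}

\subsection{Outline of the paper}

Section \ref{sec:det} is deterministic. It contains the proofs of Theorems \ref{thm:gap} and \ref{thm:lower}, and a lower bound on the second derivative of the top eigenvalue. In Section \ref{sec:barrier} we condition the disorder on the classical replica and prove Theorem \ref{thm:barrier}. In Section \ref{sec:compete} we find nearly optimal quantum states far from the classical optimum. Section \ref{sec:chaos} is devoted to Theorem \ref{thm:chaos}, and Section \ref{sec:main} completes the proof of Theorem \ref{thm:main}. A cavity estimate is deferred to Appendix \ref{app:cavity}.

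\section{Spectral gap bounds for a potential on the hypercube}\label{sec:det}

In this section $H$ is any function on $\Sigma_N$, and $\Gamma>0$. We write $K=K_\Gamma$, $\psi=\psi_\Gamma$, $\pi=\pi_\Gamma$ and $F=\lmax(K)$. The eigenvalue equation gives, for every function $f$,
\begin{equation}\label{eq:dirichlet}
\cE(f):=\langle f\psi,(F-K)f\psi\rangle=\frac\Gamma2\sum_{\tau,k}\psi(\tau)\psi(\tau^k)\big(f(\tau)-f(\tau^k)\big)^2 .
\end{equation}
This is the Dirichlet form of the chain that jumps from $\tau$ to $\tau^k$ at rate $\Gamma\psi(\tau^k)/\psi(\tau)$, which is reversible for $\pi$. Consequently
\begin{equation}\label{eq:minmax}
\lambda_1(\Gamma)=\min_f\frac{\cE(f)}{\Var_\pi(f)},
\end{equation}
where $f$ ranges over nonconstant functions, taken to be even if we work in the even subspace. Since $\sum_\tau\psi(\tau)\psi(\tau^k)\leq1$, we also have
\begin{equation}\label{eq:lip}
\cE(f)\leq\frac\Gamma2\sum_k\max_\tau\big(f(\tau)-f(\tau^k)\big)^2 .
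\end{equation}

\subsection{Upper bound through an overlap barrier}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:gap}}]
Write $R=R(\cdot,\sigma_*)$, and let $f$ be the indicator of $\{|R|>3\nu/4\}$, which is even. The map $\Gamma\mapsto\pi_\Gamma(f)$ is continuous on $(0,\infty)$. It tends to $1$ as $\Gamma\to0$, because $\pi_\Gamma(H)\geq F-N\Gamma\geq\max H-N\Gamma$. Hence we may fix $\Gamma\leq\Gamma_1$ with $\pi_\Gamma(f)=1/2$.

If $\nu/2\leq|R(\tau)|\leq\nu$, then $F-H(\tau)\geq bN$, and so
\[
\psi(\tau)=\frac{\Gamma}{F-H(\tau)}\sum_k\psi(\tau^k)\leq\frac{\Gamma_1}{b}\max_k\psi(\tau^k).
\]
If $f(\tau)\neq f(\tau^k)$, then $|R|$ is within $2/N$ of $3\nu/4$ at both $\tau$ and $\tau^k$. A flip changes $R$ by $2/N$, so from either point we may iterate the last bound $n=\lfloor\nu N/8\rfloor$ times. This gives $\cE(f)\leq N2^N\Gamma_1(\Gamma_1/b)^{2n}$. Since $\Var_\pi(f)=1/4$, the result follows from \eqref{eq:minmax}.
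\end{proof}

\subsection{Lower bound by comparison with the simple random walk}

We combine a Harnack inequality with the comparison argument of Holley and Stroock \cite{HS87}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:lower}}]
For $s>0$ we have $e^{sK}\geq e^{s\min H}e^{s\Gamma\sum X_k}$ entrywise, and each entry of $e^{s\Gamma\sum X_k}$ is at least $(\sinh s\Gamma)^N$. Take $s=1/(1+\Gamma)$. As $\psi=e^{-sF}e^{sK}\psi$ and $F\leq\max H+N\Gamma$, we get
\[
\frac{\min\psi}{\max\psi}\geq e^{-(\max H-\min H+N)}\Big(\frac\Gamma{1+\Gamma}\Big)^N .
\]
The operator $\sum_k(1-X_k)$ has spectral gap $2$. Writing $\bar f$ for the uniform average of $f$, it follows that
\[
\cE(f)\geq2\Gamma(\min\psi)^2\sum_\tau(f(\tau)-\bar f)^2\geq2\Gamma\Big(\frac{\min\psi}{\max\psi}\Big)^2\Var_\pi(f).\qedhere
\]
\end{proof}

\subsection{A lower bound on the susceptibility}

Define the \emph{local fields} $h_i(\tau)=\frac12\big(H(\tau)-H(\tau^i)\big)$, and let
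\begin{equation}\label{eq:Xi}
\Xi=\big(\lmax(K+h_1)-F\big)_+ .
\end{equation}
This quantity measures how strongly the first spin is pinned. The next lemma shows that the response of the ground state to a perturbation at this spin is at least polynomial in $\Gamma$ and $1/(\Gamma+\Xi)$.

\begin{lem}\label{lem:curv}
Let $\theta:\Sigma_N\to[-1,1]$ be independent of $\tau_1$ and $\tau_2$, with $|\theta(\tau)-\theta(\tau^k)|\leq N^{-1/2}$ for all $\tau$ and $k$. Let $W=(\tau_1-\tau_2)\theta$. Then
\[
\frac{d^2}{du^2}\Big|_{u=0}\lmax(K+uW)\geq\frac{\Gamma^3\,\pi(\theta^2)^8}{10^3(\Gamma+\Xi)^4}.
\]
\end{lem}

\begin{proof}
Let $\phi=|\theta|$ and $T=\sum_\tau\phi(\tau)\psi(\tau)\psi(\tau^1)$. We first bound $T$ from below.

Let $P=F-K+\Gamma X_1$. By the Perron--Frobenius theorem $P$ is positive definite. Its off-diagonal entries are nonpositive, so $P^{-1}=\int_0^\infty e^{-sP}ds$ has nonnegative entries. Put $\chi=\phi X_1\psi=X_1\phi\psi$. Since $P\psi=\Gamma X_1\psi\geq\Gamma\chi$ entrywise,
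\[
T=\langle\chi,\psi\rangle\geq\Gamma\langle\chi,P^{-1}\chi\rangle\geq\frac{\Gamma\|\chi\|^4}{\langle\chi,P\chi\rangle}.
\]
Here $\|\chi\|^2=\pi(\theta^2)$. Since $X_1PX_1=P+2h_1$,
\[
\langle\chi,P\chi\rangle=\cE(\phi)+\Gamma\langle\phi\psi,X_1\phi\psi\rangle+2\langle\phi\psi,h_1\phi\psi\rangle .
\]
By \eqref{eq:Xi} we have $\langle\phi\psi,h_1\phi\psi\rangle\leq\Xi+\cE(\phi)$, and by \eqref{eq:lip} we have $\cE(\phi)\leq\Gamma/2$. Thus $T\geq\Gamma\pi(\theta^2)^2/(3(\Gamma+\Xi))$.

Next, $|W(\tau)-W(\tau^1)|=2\phi(\tau)$. Pairing $\tau$ with $\tau^1$ and then using the Cauchy--Schwarz inequality,
\[
\Var_\pi(W)\geq\sum_\tau\phi(\tau)^2\min\{\psi(\tau),\psi(\tau^1)\}^2\geq T^2/2 .
\]
Let $v=(W-\pi(W))\psi$. The second derivative in the statement equals $2\langle v,(F-K)^{-1}v\rangle$, where the inverse is taken on $\psi^\perp$. This is at least $2\Var_\pi(W)^2/\cE(W)$, and $\cE(W)\leq6\Gamma$ by \eqref{eq:lip}. The second derivative is therefore at least $T^4/(12\Gamma)$.
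\end{proof}

\section{Overlap barriers in the $p$-spin model}\label{sec:barrier}

We return to the $p$-spin Hamiltonian. From now on $N$ is large, and $c,C$ denote positive constants that depend only on $p$ and may change from line to line. Let $E_N=\E\max H$, so that $cN\leq E_N\leq CN$. Each $H_g(\tau)$ is $\sqrt N$-Lipschitz in $g$.

We will use the following two known facts.

\begin{lem}\label{lem:lc}
Let $\mu$ be a probability measure that has a log-concave density with respect to a standard Gaussian measure $\gamma$. The density may vanish outside a convex set. Let $m$ be the mean of $\mu$, and let $f$ be $\ell$-Lipschitz.
\begin{enumerate}
\item[(a)] We have $\Var_\mu(f)\leq\ell^2$, and $\mu(f\geq\E_\mu f+u)\leq e^{-u^2/(2\ell^2)}$ for $u\geq0$.
\item[(b)] If $f$ is also convex, then $\E_\mu f(g)\leq\E_\gamma f(g+m)$.
\end{enumerate}
\end{lem}

Part (a) holds because $\mu$ is the image of $\gamma$ under a $1$-Lipschitz map \cite{Caf00}. Part (b) is Harg\'e's inequality \cite[Theorem 1.1]{Har04}.

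\subsection{Conditioning on the classical replica}

It is convenient to replace $\sigma_*$ by a Gibbs sample at a very low temperature. Set
\[
\beta=N^2,\qquad G(\tau)=G_g(\tau)=\frac{e^{\beta H_g(\tau)}}{\sum_{\tau'}e^{\beta H_g(\tau')}},
\]
and write $\langle\cdot\rangle$ for the average over $\tau\sim G$. Given $g$, let $\sigma$ have law $G_g$. As in the construction of Franz and Parisi \cite{FP95}, we look at the landscape from $\sigma$.

For $\rho\in\Sigma_N$, the gauge transformation $g_I\mapsto g_I\rho_I$ preserves $\gamma$ and relabels $\Sigma_N$ by $\tau\mapsto(\rho_i\tau_i)_i$. This relabelling preserves overlaps and commutes with each $X_k$. We may therefore condition on $\sigma=\one=(1,\dots,1)$, and we then write $R=R(\tau,\one)$. The conditional law of $g$ is
\[
Q(dg)=2^NG_g(\one)\,\gamma(dg).
\]
It is invariant under permutations of the sites. Its density is log-concave, because the logarithm of the partition function is convex in $g$. Gauge invariant functions of $g$, such as $\max H$, $F$ and $\Xi$, have the same law under $Q$ as under $\gamma$.

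\begin{lem}\label{lem:planted}
The following hold.
\begin{enumerate}
\item[(a)] $\beta\,\E_Q\langle1-R^p\rangle\leq C$.
\item[(b)] There is an $\alpha=\alpha_N\in[c,C]$ such that $\E_QH(\tau)=\alpha NR^p+O(1)$, uniformly in $\tau$.
\item[(c)] With probability $1-O(1/N)$, $\sigma$ maximizes $H$ and $\lambda_1(0)\geq2N^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha_I=\beta\E_Q\langle1-\tau_I\rangle\geq0$. Gaussian integration by parts gives $\E_Qg_I=N^{-(p-1)/2}\alpha_I$, so that
\[
\E_QH(\tau)=N^{1-p}\sum_I\alpha_I\tau_I .
\]
At $\tau=\one$ the right side is $N\beta\E_Q\langle1-R^p\rangle$. The left side is $\E\langle H\rangle$, which lies between $E_N-N\log2/\beta$ and $E_N$. This proves (a).

By symmetry, $\alpha_I$ takes a common value $\alpha$ on tuples with distinct entries, and $\alpha\leq C$ by (a). For any $I$ we have $\tau_I=\prod_{i\in S}\tau_i$, where $|S|\leq p$ and $p-|S|$ is even. Choose a $p$-set $S_1\supset S$, and write the even set $S_1\setminus S$ as the symmetric difference of two $p$-sets. This expresses $\tau_I$ as a product of three monomials with $p$ distinct indices. For signs, $1-xyz\leq(1-x)+(1-y)+(1-z)$, and so $\alpha_I\leq3\alpha$. Only $O(N^{p-1})$ tuples have a repeated entry, which gives the expansion in (b). Evaluating it at $\tau=\one$ shows that $\alpha\geq c$.

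For (c), identify $\tau$ with $-\tau$ if $p$ is even. Distinct points then satisfy $1-R^p\geq2/N$. By (a), two independent samples from $G$ differ with probability at most $C/N$. Given $g$, the probability that they agree is at most the largest atom of $G$, so this atom has expectation at least $1-C/N$. With probability $1-O(1/N)$, it follows that $\sigma$ is this atom and that its weight is at least $9/10$. On that event $\lambda_1(0)\geq\beta^{-1}\log9$.
\end{proof}

\subsection{The cost of overlap with a fixed direction}

\begin{lem}\label{lem:cost}
There is a $c_1>0$ such that for all $\rho\in\Sigma_N$ and $r\in[0,1]$,
\[
\E\max_{|R(\tau,\rho)|\geq r}H(\tau)\leq E_N-c_1r^2N+C\sqrt N .
\]
\end{lem}

\begin{proof}
By gauge symmetry the left side does not depend on $\rho$. Call it $E_N-\Delta$. Let $\rho$ be uniform on $\Sigma_N$ and let $\tilde H$ be a copy of $H$, with $\rho,H,\tilde H$ independent. We claim that for every fixed nonempty $S\subset\Sigma_N$,
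\begin{equation}\label{eq:width}
\E\max_{\tau\in S}|\rho\cdot\tau|\leq C\Big(\E\max_{\tau\in S}\tilde H(\tau)+\sqrt N\Big).
\end{equation}
Let $d$ be the canonical metric of $\tilde H$. By the majorizing measure theorem \cite[Theorem 2.4.1]{Tal14}, there are sets $T_n\subset S$ with $|T_n|\leq2^{2^n}$ such that
\[
\max_{\tau\in S}\sum_{n\geq0}2^{n/2}d(\tau,T_n)\leq C\,\E\max_S\tilde H .
\]
Moreover,
\[
d(\tau,\tau')^2\geq2N(1-|R(\tau,\tau')|)=\min\{|\tau-\tau'|^2,|\tau+\tau'|^2\}.
\]
The process $\rho\cdot\tau$ on $S\cup(-S)$ is subgaussian for the Euclidean metric. We apply the generic chaining bound \cite[Section 2.2]{Tal14} to it, using one point at level $0$ and the set $T_n\cup(-T_n)$ at level $n+1$. This gives \eqref{eq:width}.

Now let $S=\{\tau:H(\tau)\geq\max H-\Delta-4\sqrt N\}$. The constrained and unconstrained maxima of $H$ both have variance at most $N$. By Chebyshev's inequality, with probability at least $1/2$ the set $S$ contains a $\tau$ with $|\rho\cdot\tau|\geq rN$. Applying \eqref{eq:width} conditionally on $H$, we get $\E\max_S\tilde H\geq crN-\sqrt N$. Hence for $u\in[0,1]$,
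\[
\sqrt{1+u^2}\,E_N=\E\max(H+u\tilde H)\geq E_N-\Delta-4\sqrt N+u(crN-\sqrt N).
\]
Thus $\Delta\geq curN-Cu^2N-5\sqrt N$. We conclude by taking $u$ to be a small multiple of $r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:barrier}}

Conditioning on $\sigma$ raises the landscape at overlap $r$ by order $r^pN$, whereas this overlap costs order $r^2N$. This is where we use that $p\geq3$. We will also need the barrier for correlated disorders. Let $\tilde g$ be an independent copy of $g$, and for $t\in[0,1]$ put $g_t=tg+\sqrt{1-t^2}\,\tilde g$. As before, $\sigma$ is sampled from $G_g$.

\begin{prop}\label{prop:barrier}
There are $\nu\in(0,1/2)$, $t_0\in(0,1)$ and $c_0>0$ with the following property. For $t\in[0,1]$ and $N^{-1/5}\leq r\leq\nu$, let $B(r,t)$ be the set of $\tau$ with $|R(\tau,\sigma)|\geq r$ for which at least one of the conditions
\[
|R(\tau,\sigma)|\leq\nu,\qquad R(\tau,\sigma)^p<0,\qquad t\leq t_0
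\]
holds. Then
\[
\prob\Big(\max_{B(r,t)}H_{g_t}\geq\max H_{g_t}-c_0r^2N\Big)\leq e^{-cNr^4}
\qquad\text{and}\qquad
\E\,G_{g_t}(B(r,t))\leq e^{-cNr^4}.
\]
\end{prop}

\begin{proof}
Condition on $\sigma=\one$, so that $(g,\tilde g)$ has law $Q\otimes\gamma$. Let $q$ be a value taken by $R$ on $B(r,t)$. The function $Y_q=\max_{R=q}H_{g_t}$ is convex and $\sqrt N$-Lipschitz in $(g,\tilde g)$. By Lemmas \ref{lem:lc}(b), \ref{lem:planted}(b) and \ref{lem:cost},
\[
\E_{Q\otimes\gamma}Y_q\leq E_N-c_1q^2N+t\alpha q^pN+C\sqrt N .
\]
If $\nu$ and $t_0$ are small, each of the three conditions implies that $t\alpha q^p\leq c_1q^2/4$. Since $q^2\geq N^{-2/5}$, the expectation is then at most $E_N-c_1r^2N/2$.

By Lemma \ref{lem:lc}(a), $Y_q$ exceeds its mean by $c_1r^2N/8$ with probability at most $e^{-cNr^4}$. The same bound holds for the event that $\max H_{g_t}\leq E_N-c_1r^2N/8$. There are at most $N+1$ values of $q$, and $Nr^4\geq N^{1/5}$, so a union bound gives the first claim with $c_0=c_1/4$. Outside that event $G_{g_t}(B(r,t))\leq2^Ne^{-\beta c_0r^2N}\leq e^{-N}$, which gives the second.
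\end{proof}

We fix this value of $\nu$ for the rest of the paper.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:barrier}}]
Apply Proposition \ref{prop:barrier} with $t=1$ and $r=\nu/2$, and then Lemma \ref{lem:planted}(c).
\end{proof}

\section{Nearly optimal states far from the classical optimum}\label{sec:compete}

For $\Gamma>0$, define
\begin{equation}\label{eq:M}
F=\lmax(K_\Gamma),\qquad F^\circ=\lmax\big(K_\Gamma-N^{1/5}R(\cdot,\sigma)^2\big),\qquad M=F-F^\circ\geq0 .
\end{equation}
The goal of this section is to show that the penalty in $F^\circ$ costs very little.

\begin{prop}\label{prop:M}
For every $\Gamma>0$, we have $\E M\leq C\log^2N$.
\end{prop}

We deduce this from disorder chaos for the classical replica, in the spirit of Chatterjee's passage from chaos to multiple valleys \cite{Cha14}. Disorder chaos at a fixed noise level is well known \cite{Cha14,Eld20}. We need it at a much smaller noise, and we get this from the barrier by repeatedly doubling the noise. A similar use of positivity for reversible chains appears in the work of Huang and Sellke \cite{HS25}.

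\begin{lem}\label{lem:disorder}
Let $s=2N^{-1}\log^2N$ and $t=e^{-s}$. Given the disorder, let $\sigma\sim G_g$ and $\sigma'\sim G_{g_t}$ be independent. Then $\E R(\sigma,\sigma')^2\leq2N^{-2/5}$.
\end{lem}

\begin{proof}
For any $s>0$, let $q(s)=\prob(|R(\sigma,\sigma')|>\nu)$, where $t=e^{-s}$. Put $s_0=\log(1/t_0)$. By Proposition \ref{prop:barrier} there is an $\eps=e^{-cN}$ such that $q(s)\leq\eps$ for $s\geq s_0$, and such that
\[
\prob\big(\nu^2/2\leq|R(\sigma,\sigma')|\leq\nu\big)\leq\eps\qquad\text{for all }s>0 .
\]

Given $(g,\sigma)$, let $(g',\sigma')$ and $(g'',\sigma'')$ be independent copies of $(g_t,\sigma')$. The disorders $g'$ and $g''$ have correlation $e^{-2s}$. Let $\cA$ be the event that $|R(\sigma,\sigma')|$ and $|R(\sigma,\sigma'')|$ both exceed $\nu$. By Jensen's inequality, $\prob(\cA)\geq q(s)^2$.

Conditionally on $(g,\sigma)$ and $\cA$, the vectors $\sigma'$ and $\sigma''$ are still independent and identically distributed. Let $S$ be the conditional mean of $\sigma'\sigma'^{\top}/N$. The conditional mean of $R(\sigma',\sigma'')^2$ is then
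\[
\|S\|_{\mathrm{HS}}^2\geq\big(\sigma^\top S\sigma/N\big)^2\geq\nu^4 .
\]
So $|R(\sigma',\sigma'')|\geq\nu^2/2$ with conditional probability at least $\nu^4/2$, and
\[
q(2s)+\eps\geq\tfrac12\nu^4q(s)^2 .
\]
It follows that $U(s)=\max\{\nu^4q(s)/4,\eps\}$ satisfies $U(s)^2\leq U(2s)$. For $s\leq s_0$, choose $k$ with $s_0\leq2^ks<2s_0$. Then $U(s)\leq\eps^{2^{-k}}$, so $q(s)\leq Ce^{-cNs}$.

By Proposition \ref{prop:barrier} with $r=N^{-1/5}$, we conclude that
\[
\E R(\sigma,\sigma')^2\leq N^{-2/5}+e^{-cN^{1/5}}+Ce^{-cNs}.
\]
The last two terms are negligible when $s=2N^{-1}\log^2N$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:M}}]
Let $t=\exp(-N^{-1}\log^2N)$, and realize the disorder as $g=tg'+\sqrt{1-t^2}\,\tilde g$, with $g'$ and $\tilde g$ independent. Let $\psi'$ be the ground state for $g'$ and let $\pi'=\psi'^2$. We use $\psi'$ as a trial vector for $F^\circ$. Since $\psi'$ is independent of $\tilde g$,
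\[
\E\langle\psi',K_\Gamma\psi'\rangle=\E F-(1-t)\E\pi'(H_{g'})\geq\E F-(1-t)E_N\geq\E F-C\log^2N .
\]
For the penalty, let $S=\E[\sigma\sigma^\top/N\mid g']$. Given $g'$, the mean of $\pi'(R(\cdot,\sigma)^2)$ is $\pi'(\tau^\top S\tau/N)\leq\|S\|_{\mathrm{HS}}$. Now $\E\|S\|^2_{\mathrm{HS}}$ is the mean square overlap of Gibbs samples from two disorders with correlation $t^2$. By Lemma \ref{lem:disorder}, $\E\pi'(R(\cdot,\sigma)^2)\leq\sqrt2N^{-1/5}$. Hence $\E F^\circ\geq\E F-C\log^2N-\sqrt2$.
\end{proof}

\section{Chaos in the transverse field}\label{sec:chaos}

In this section we prove Theorem \ref{thm:chaos}. We work under $Q$, and we set
\[
\eta=\tfrac12\nu^{2p-2},\qquad a=\frac\eta{100},\qquad L=\sqrt{\frac{p\log N}{10}} .
\]
We fix $\Gamma\in[N^{-a},A]$ and write $K=K_\Gamma$. Constants may now also depend on $A$.

We will estimate in two ways the second derivative of $F$ in a direction that involves two sites with local fields close to $L$. Integration by parts shows that it is small on average. Lemma \ref{lem:curv} shows that it is not small if the ground state is correlated with $\one$.

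\subsection{Strongly pinned sites}

Write $h_i(\one)=g\cdot e_i$, with $e_i\in\R^{N^p}$. Adding $ue_i$ to $g$ adds $uV_i$ to $H$, where
\begin{equation}\label{eq:V}
V_i(\tau)=\Cov_\gamma(h_i(\one),H(\tau))=\frac N2\int_{R-2\tau_i/N}^Rps^{p-1}\,ds=p\tau_iR^{p-1}+O(1/N).
\end{equation}
The integral is over an interval of length $2/N$ inside $[-1,1]$. Thus $|V_i(\tau)|\leq V_i(\one)\leq p$, and consequently
\begin{equation}\label{eq:mono}
G_{g+ue_i}(\one)\geq G_g(\one)\qquad\text{for all }u\geq0 .
\end{equation}
Expanding the covariance in the same way gives, for all $\tau,\tau'\in\Sigma_N$,
\begin{equation}\label{eq:cov}
\Cov_\gamma(h_i(\tau),h_j(\tau'))=p\,\tau_i\tau_i'\,R(\tau,\tau')^{p-1}\,1_{i=j}+O(1/N).
\end{equation}
In particular the Gram matrix of $(e_i)_{i\leq N}$ has bounded operator norm. Also, $\E_Qh_i(\one)=O(1)$ by Lemma \ref{lem:planted}(b).

Let $\omega=|e_1-e_2|=\sqrt{2p}+O(1/N)$, and define
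\[
y=\frac{h_1(\one)+h_2(\one)}2,\qquad z=\frac{h_1(\one)-h_2(\one)}\omega .
\]
Under $\gamma$ these are independent centered Gaussians, with variances $p/2+O(1/N)$ and $1$. Let $\partial$ be the derivative in the direction $(e_1-e_2)/\omega$, so that $\partial z=1$ and $\partial y=0$. By \eqref{eq:V},
\begin{equation}\label{eq:D}
D(\tau):=\partial H(\tau)=\frac p\omega(\tau_1-\tau_2)\theta(\tau),\qquad
\theta(\tau)=\frac N4\int_{\bar R-2/N}^{\bar R+2/N}s^{p-1}\,ds,\qquad\bar R=\frac1N\sum_{k\geq3}\tau_k .
\end{equation}
The function $\theta$ satisfies the hypotheses of Lemma \ref{lem:curv}, and $\theta=R^{p-1}+O(1/N)$. In particular, $|D|\leq C(R^2+1/N)$. Note that $D(\one)=0$.

Consider the events
\[
S_1=\{|y-L|\leq1,\ |z|\leq1\}\subset S_2=\{|y-L|\leq2,\ |z|\leq2\}.
\]
By the choice of $L$, and by Lemma \ref{lem:lc}(a) applied to $y$,
\begin{equation}\label{eq:strong}
\gamma(S_1)\geq N^{-1/10-o(1)},\qquad Q(S_2)\leq N^{-1/10+o(1)} .
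\end{equation}
The next lemma says that on $S_2$ the classical system hardly feels the direction $\partial$. The point is the gain of $\eta$ in the exponent over \eqref{eq:strong}.

\begin{lem}\label{lem:frozen}
We have $\eps_N:=\beta\,\E_Q\big[1_{S_2}\langle|D|\rangle\big]\leq N^{-(1+\eta)/10+o(1)}$.
\end{lem}

\begin{proof}
We split the Gibbs average according to the overlap. If $|R|\leq N^{-1/5}$, then $|D|\leq CN^{-2/5}(1-R^p)$. These $\tau$ contribute $O(N^{-2/5})$ by Lemma \ref{lem:planted}(a). The set $B(N^{-1/5},1)$ contributes at most $C\beta e^{-cN^{1/5}}$ by Proposition \ref{prop:barrier}. We are left with $R>\nu$ and, when $p$ is even, with $R<-\nu$. The latter case reduces to the former by the symmetry $\tau\mapsto-\tau$.

Let $\mathcal T=\{\tau:R>\nu,\ \tau_1\neq\tau_2\}$. It remains to bound $\beta\sum_{\tau\in\mathcal T}\E_Q[1_{S_2}G(\tau)]$. Among the configurations with a given $R\geq0$, the proportion with $\tau_1\neq\tau_2$ is at most $1-R^2\leq1-R^p$. By permutation invariance and Lemma \ref{lem:planted}(a),
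\begin{equation}\label{eq:mass}
\beta\sum_{\tau\in\mathcal T}\E_QG(\tau)\leq C .
\end{equation}

Let $\cG$ be the set of $g$ with $|\langle g,x_1\otimes\dots\otimes x_p\rangle|\leq C_0\sqrt N$ for all unit vectors $x_1,\dots,x_p$. This set is convex and invariant under gauge transformations and permutations. A standard net argument gives $Q(\cG^c)=\gamma(\cG^c)\leq e^{-N}$ for a suitable $C_0$. On $\cG$, the polynomial $H$ satisfies $|\nabla H|\leq C\sqrt N$ and $\|\nabla^2H\|_{\mathrm{op}}\leq C$ throughout $[-1,1]^N$. Put
\[
\cG_\tau=\{g\in\cG:h_k(\tau)\geq-1\text{ for all }k\}.
\]
If $h_k(\tau)<-1$, then $G(\tau)\leq e^{-2\beta}G(\tau^k)$. Hence
\begin{equation}\label{eq:unstable}
\beta\sum_\tau\E_Q\big[G(\tau)1_{\cG_\tau^c}\big]\leq\beta\big(e^{-N}+Ne^{-2\beta}\big).
\end{equation}
Let $Q_\tau$ be the probability measure proportional to $1_{\cG_\tau}G(\tau)\,Q(dg)$. It has a log-concave density with respect to $\gamma$, and it is invariant under the permutations that fix $\tau$. By \eqref{eq:mass} and \eqref{eq:unstable}, it suffices to show that $Q_\tau(S_2)\leq N^{-(1+\eta)/10+o(1)}$ uniformly in $\tau\in\mathcal T$.

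We may assume that $\tau_1=-1$ and $\tau_2=1$. Let $J=\{k:\tau_k=-1\}$, so that $1\leq|J|\leq N/2$. On $\cG$, Taylor's formula gives $h_k(x)=x_k\nabla_kH(x)+O(1)$ for $x\in\Sigma_N$. Since $|\one-\tau|=2\sqrt{|J|}$,
\[
\sum_{k\in J}\big(h_k(\one)+h_k(\tau)\big)\leq\sqrt{|J|}\,|\nabla H(\one)-\nabla H(\tau)|+C|J|\leq C|J|,
\qquad\sum_{k\notin J}h_k(\one)\leq CN .
\]
By the invariance of $Q_\tau$, the variables $h_1(\one)+h_1(\tau)$ and $h_2(\one)$ both have $Q_\tau$-mean at most $C$.

Let $r=R^{p-1}\in(0,1]$, and consider the linear function of $g$
\[
\ell=h_1(\one)+h_2(\one)+r\,h_1(\tau).
\]
On $\cG_\tau$ we have $rh_1(\tau)\leq h_1(\tau)+1$, so $\E_{Q_\tau}\ell\leq C$. On $S_2\cap\cG_\tau$ we have $\ell\geq2L-5$. By \eqref{eq:cov}, the squared Lipschitz constant of $\ell$ is $\Var_\gamma(\ell)=p(2-r^2)+O(1/N)$. Lemma \ref{lem:lc}(a) now yields
\[
Q_\tau(S_2)\leq\exp\Big(-\frac{(2L-C)^2}{2p(2-r^2)+C/N}\Big)\leq\exp\Big(-\frac{L^2}p\Big(1+\frac{r^2}2\Big)+CL\Big).
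\]
Since $r^2/2\geq\eta$ and $L^2/p=\frac1{10}\log N$, this is the required bound.
\end{proof}

\subsection{Upper bound on the susceptibility}

Both $F$ and $F^\circ$ are simple eigenvalues, so they are smooth in $g$. The function $F$ is convex. Moreover $|\partial F|$ and $|\partial F^\circ|$ are at most $\max|D|\leq C$.

\begin{prop}\label{prop:upper}
We have $\E_Q[1_{S_1}\partial^2F]\leq N^{-1/10-\eta/20+o(1)}$.
\end{prop}

\begin{proof}
Fix a smooth $\kappa:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Write $\partial^*f=zf-\partial f$, and set
\[
w_0=\kappa(y-L)\kappa(z),\qquad w_1=\partial^*w_0,\qquad w_2=\partial^*w_1 .
\]
These functions vanish outside $S_2$. They are bounded and Lipschitz in $(y,z)$, uniformly in $N$. We begin with three observations.

First, $\partial\log G(\one)=-\beta\langle D\rangle$. So for bounded $\varphi$ that is locally Lipschitz in $g$, and for $j=0,1$, integration by parts in $z$ gives
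\begin{equation}\label{eq:ibp}
\big|\E_Q[w_j\,\partial\varphi]-\E_Q[w_{j+1}\varphi]\big|=\beta\,\big|\E_Q[w_j\varphi\langle D\rangle]\big|\leq C\|\varphi\|_\infty\,\eps_N .
\end{equation}
Taking $\varphi=1$ shows that $|\E_Qw_2|\leq C\eps_N$.

Second, let $f$ be $w_2$ or $|w_1|$, and let $Y$ be a bounded function of $g$ that is invariant under permutations of the sites. Let $\bar f$ be the average of the $\lfloor N/2\rfloor$ copies of $f$ obtained by replacing the sites $(1,2)$ with $(2k-1,2k)$. As a function of $(h_i(\one))_{i\leq N}$, and hence of $g$, it is $CN^{-1/2}$-Lipschitz. By the invariance of $Q$ and Lemma \ref{lem:lc}(a),
\begin{equation}\label{eq:selfav}
|\Cov_Q(f,Y)|=|\Cov_Q(\bar f,Y)|\leq C\|Y\|_\infty N^{-1/2}.
\end{equation}

Third, let $\psi^\circ$ be the unit eigenvector corresponding to $F^\circ$. Then
\[
N^{1/5}\langle\psi^\circ,R^2\psi^\circ\rangle=\langle\psi^\circ,K\psi^\circ\rangle-F^\circ\leq M .
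\]
Since $\partial F^\circ=\langle\psi^\circ,D\psi^\circ\rangle$ and $|D|\leq C(R^2+1/N)$, Proposition \ref{prop:M} gives
\begin{equation}\label{eq:Fcirc}
\E_Q|\partial F^\circ|\leq CN^{-1/5}\log^2N .
\end{equation}

Now let $x=N^{\eta/20}$ and $M_x=\min\{M,x\}$. Almost everywhere,
\[
\partial F=\partial F^\circ+1_{M\geq x}\,\partial M+\partial M_x .
\]
We use that $\partial^2F\geq0$, and apply \eqref{eq:ibp} with $\varphi=\partial F$ and then with $\varphi=M_x$. This gives
\begin{align*}
\E_Q[1_{S_1}\partial^2F]&\leq\E_Q[w_0\,\partial^2F]\leq\E_Q[w_1\,\partial F]+C\eps_N\\
&\leq C\,\E_Q|\partial F^\circ|+C\,\E_Q\big[|w_1|1_{M\geq x}\big]+\E_Q[w_2M_x]+Cx\eps_N .
\end{align*}
The variable $M$ is permutation invariant. By \eqref{eq:selfav}, Proposition \ref{prop:M} and Markov's inequality,
\[
\E_Q\big[|w_1|1_{M\geq x}\big]\leq C\,Q(S_2)\frac{\log^2N}x+CN^{-1/2},
\qquad\E_Q[w_2M_x]\leq Cx\big(\eps_N+N^{-1/2}\big).
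\]
By \eqref{eq:strong}, \eqref{eq:Fcirc} and Lemma \ref{lem:frozen}, every term is at most $N^{-1/10-\eta/20+o(1)}$.
\end{proof}

\subsection{Lower bound on the susceptibility}

For $\delta>0$ and $i\neq j$, let $\cA_\delta(i,j)$ be the event that some unit vector $\chi$ satisfies
\begin{equation}\label{eq:event}
\langle\chi,K\chi\rangle\geq F-1,\qquad\langle\chi,(V_i+V_j)\chi\rangle\geq\delta .
\end{equation}

\begin{prop}\label{prop:lower}
For every fixed $\delta>0$, we have $Q(\cA_\delta(1,2))\to0$.
\end{prop}

\begin{proof}
Recall $\Xi$ from \eqref{eq:Xi}, and let
\[
\cA=\cA_\delta(1,2)\cap\big\{|h_1(\one)|\leq\sqrt L,\ |h_2(\one)|\leq\sqrt L,\ \Xi\leq L\big\}.
\]
Under $Q$, the variables $h_i(\one)$ have bounded mean and variance. By Lemma \ref{lem:cavity} in the appendix, $\E_Q\Xi\leq C$. It therefore suffices to show that $Q(\cA)\to0$.

Let $g\in\cA$, and let $g_*$ be any point of $S_1$ of the form $g_*=g+u_1e_1+u_2e_2$. By \eqref{eq:cov}, $u_i=L/p+O(\sqrt L)>0$ for $i=1,2$. Thus \eqref{eq:mono} gives
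\begin{equation}\label{eq:density}
G_{g_*}(\one)\geq G_g(\one).
\end{equation}
The Hamiltonian changes by $U=u_1V_1+u_2V_2$, and $|U|\leq4L|\theta|+CL/N$. Let $\pi_*$ be the ground state measure for $g_*$, and let $\chi$ be as in \eqref{eq:event} for $g$. The variational principle, used once for $g$ and once for $g_*$, gives
\[
\pi_*(U)\geq F(g_*)-F(g)\geq\langle\chi,U\chi\rangle-1\geq\frac{\delta L}p-C\sqrt L .
\]
Hence $\pi_*(|\theta|)\geq\delta/(5p)$ for large $N$. Furthermore, $\Xi(g_*)\leq\Xi(g)+3\max|U|\leq CL$. By \eqref{eq:D} and Lemma \ref{lem:curv}, there is a $c_\delta>0$ such that
\begin{equation}\label{eq:curv}
\partial^2F(g_*)\geq c_\delta\Gamma^3L^{-4}.
\end{equation}

Decompose $\gamma$ as a product over the plane spanned by $e_1,e_2$ and its orthogonal complement. On each translate of this plane, \eqref{eq:density} and \eqref{eq:curv} show that at every point of $S_1$, the function $G(\one)\,\partial^2F$ is at least $c_\delta\Gamma^3L^{-4}$ times the Gaussian average of $1_\cA G(\one)$ over that translate. The event $S_1$ depends only on the coordinates in the plane. Integrating, we obtain
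\[
\E_Q[1_{S_1}\partial^2F]\geq c_\delta\Gamma^3L^{-4}\,\gamma(S_1)\,Q(\cA).
\]
By \eqref{eq:strong} and Proposition \ref{prop:upper}, it follows that $Q(\cA)\leq\Gamma^{-3}N^{-\eta/20+o(1)}\leq N^{-\eta/50+o(1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chaos}}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:chaos}}]
By Lemma \ref{lem:planted}(c) we may replace $\sigma_*$ by $\sigma$. It is then enough to show that for each $\eps>0$, the events $\{\pi_\Gamma(R^p\geq\eps)\geq\eps\}$ and $\{\pi_\Gamma(R^p\leq-\eps)\geq\eps\}$ have vanishing $Q$-probability.

Suppose that the first event occurs. Let $f:\R\to[0,1]$ be $(2/\eps)$-Lipschitz, with $f=0$ on $(-\infty,\eps/2]$ and $f=1$ on $[\eps,\infty)$. Let $\chi$ be the normalization of $f(R^p)\psi_\Gamma$. By \eqref{eq:dirichlet} and \eqref{eq:lip},
\[
\langle\chi,(F-K)\chi\rangle\leq C\eps^{-3}/N\leq1 .
\]
The vector $\chi$ is supported on $\{R^p\geq\eps/2\}$. By \eqref{eq:V}, the average of $\langle\chi,(V_i+V_j)\chi\rangle$ over pairs $i\neq j$ is therefore at least $p\eps-O(1/N)$. Each term is at most $2p$, so $\cA_{p\eps/2}(i,j)$ occurs for a proportion at least $\eps/8$ of the pairs. By permutation invariance, the first event has probability at most $(8/\eps)\,Q(\cA_{p\eps/2}(1,2))$. This tends to zero by Proposition \ref{prop:lower}.

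The second event is empty unless $p$ is odd. Let $F^-$ be the maximum of $\langle\chi,K\chi\rangle$ over unit vectors supported on $\{R^p\leq-\eps/2\}$. On the second event, the same localization gives $F^-\geq F-1$. However, $F^-$ is convex and $\sqrt N$-Lipschitz in $g$, so by Lemmas \ref{lem:lc}(b) and \ref{lem:planted}(b),
\[
\E_QF^-\leq\E F-\alpha\eps N/2+C .
\]
We have $\E_QF=\E F$, and both $F$ and $F^-$ have $Q$-variance at most $N$. By Chebyshev's inequality, $Q(F^-\geq F-1)\to0$.
\end{proof}

\section{The minimum gap}\label{sec:main}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Let $\Gamma_1=N^{-a}$. By Theorems \ref{thm:barrier} and \ref{thm:chaos}, the hypotheses of Theorem \ref{thm:gap} hold with probability tending to one. On this event there is a $\Gamma\leq\Gamma_1$ with
\[
\lambda_1(\Gamma)\leq4N2^N(N^{-a}/b)^{2\lfloor\nu N/8\rfloor}\leq e^{-cN\log N},\qquad c=a\nu/5 .
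\]

With probability tending to one we also have $\max|H|\leq2N$, by a union bound, and $\lambda_1(0)\geq2N^{-2}$, by Lemma \ref{lem:planted}(c). If $\Gamma\leq N^{-4}$, Weyl's inequality then gives
\[
\lambda_1(\Gamma)\geq\lambda_1(0)-2N\Gamma\geq N^{-2}.
\]
If $\Gamma\geq N^{-u}$, where $u>0$ is fixed, Theorem \ref{thm:lower} gives
\[
\lambda_1(\Gamma)\geq\exp(-2uN\log N-CN).
\]
The choice $u=4$ proves the lower bound on the minimum. The choice $u=c/3$, together with the bound for $\Gamma\leq N^{-4}$, proves the statement about the location of the small gaps.
\end{proof}

\appendix

\section{A cavity estimate}\label{app:cavity}

Here we bound the quantity $\Xi$ of \eqref{eq:Xi}. In the spirit of the cavity method \cite{ASS03}, we compare one spin with doubled couplings to four spins with ordinary couplings.

\begin{lem}\label{lem:cavity}
For every $\Gamma>0$, we have $\E\,\Xi\leq C(1+\Gamma)$.
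\end{lem}

\begin{proof}
Write $\tau=(\tau_1,x)$ with $x\in\Sigma_{N-1}$. Then $H(\tau)=H^{e}(x)+\tau_1Y(x)$ and $h_1(\tau)=\tau_1Y(x)$, where $H^e$ and $Y$ collect the tuples in which the index $1$ appears an even and an odd number of times. These two processes are independent. For a function $W$ on $\Sigma_{N-1}$, let $\Lambda(W)=\lmax(W+\Gamma\sum_{k\geq2}X_k)$, which is convex in $W$.

A trial vector that does not depend on $\tau_1$ shows that $F\geq\Gamma+\Lambda(H^e)$. Also, $\lmax(K+h_1)\leq\Gamma+\max_\pm\Lambda(H^e\pm2Y)$. By convexity $\max_\pm\Lambda(H^e\pm2Y)\geq\Lambda(H^e)$, and therefore
\[
\Xi\leq\max_\pm\Lambda(H^e\pm2Y)-\Lambda(H^e).
\]
Given $H^e$, the two variables $\Lambda(H^e\pm2Y)$ have the same mean. Their variance is at most $4p$, since $\Var Y(x)\leq p$. Thus
\begin{equation}\label{eq:cav1}
\E\,\Xi\leq\E\Lambda(H^e+2Y)-\E\Lambda(H^e)+C .
\end{equation}

Let $\hat H$ be the $p$-spin Hamiltonian on $N+3$ sites, with the same normalization $N^{-(p-1)/2}$. Single out four of the sites, and identify the others with the coordinates of $x$. Let $H^+(x)$ be $\hat H$ with these four spins set to $+1$. Let $H^0(x)$ be the part of $\hat H$ made of the tuples that avoid them.

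Each of the processes $H^0$, $H^e$, $H^e+2Y$ and $H^+$ has a covariance of the form
\[
N^{1-p}\sum_{j=0}^p\binom pj\,c_j\,(x\cdot x')^{p-j}.
\]
The coefficients $c_j$ are, respectively,
\[
1_{j=0},\qquad1_{j\text{ even}},\qquad1_{j\text{ even}}+4\cdot1_{j\text{ odd}},\qquad4^j .
\]
They increase along this list, so each process has the law of the previous one plus an independent centered process. By Jensen's inequality and \eqref{eq:cav1},
\begin{equation}\label{eq:cav2}
\E\,\Xi\leq\E\Lambda(H^+)-\E\Lambda(H^0)+C .
\end{equation}

Let $\hat F$ and $\hat\pi$ be the top eigenvalue and the ground state measure of the system on $N+3$ sites. Let $\mathcal I$ be the set of tuples that meet the four chosen sites. By the variational principle,
\[
\Lambda(H^+)\leq\hat F\leq\Lambda(H^0)+4\Gamma+\sum_{I\in\mathcal I}g_I\frac{\partial\hat F}{\partial g_I},
\]
where we used that $\partial\hat F/\partial g_I=N^{-(p-1)/2}\hat\pi(\tau_I)$. Since $\hat F$ is convex, $\E[g_I\,\partial\hat F/\partial g_I]\geq0$ for every $I$. The sum of these expectations over all $I$ is $\E\hat\pi(\hat H)\leq CN$.

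By symmetry, the expected sum over $\mathcal I$ does not change if the four sites are chosen uniformly at random. A given tuple then lies in $\mathcal I$ with probability at most $4p/N$. The expected sum over $\mathcal I$ is therefore at most $C$, and the lemma follows from \eqref{eq:cav2}.
\end{proof}

\end{document}
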